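\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{la}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bG}{\partial\Gamma}
\newcommand{\vcd}{\operatorname{vcd}}
\newcommand{\pr}{\operatorname{pr}}

\title{Extremal discontinuous groups\\ for pseudo-Riemannian space forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study discontinuous groups for the space form $O(p+1,q)/O(p,q)$ in all
signatures. We prove: (i) their critical exponent is at most
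$(p+q-1)/(p+1)$; (ii) a sharp discontinuous group attains this bound if and
only if it is a standard cocompact group, so that the bound is attained by a
sharp group exactly in the signatures predicted by the space form conjecture;
(iii) for $p\neq3$, a cocompact discontinuous group is standard or Zariski
dense. In signature $(7,8)$, each of (ii) and (iii) characterizes the compact
forms of Kobayashi and Yoshino among all compact forms. The space form
conjecture itself is not settled here.
\end{abstract}

\tableofcontents

\section{Introduction}

The hyperquadric $X(p,q)=O(p+1,q)/O(p,q)$ is the model space of signature
$(p,q)$ and constant curvature $1$. We call a discrete subgroup of $O(p+1,q)$
a \emph{discontinuous group} if it acts properly on $X(p,q)$; torsion is
allowed. The existence of compact quotients is the subject of the following
conjecture.

\begin{conj}[\cite{Ko01}, \cite{KY}]\label{conj}
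For $p,q\geq1$, the space $X(p,q)$ has a cocompact discontinuous group if and
only if $(p,q)$ is $(1,2n)$, $(3,4n)$ or $(7,8)$.
\end{conj}

Existence in these signatures comes from uniform lattices of the groups $L$ in
Table 2.1. The first two series are due to Kulkarni; for the third, see
Kobayashi--Yoshino \cite{KY}. We say that $\Gamma$ is \emph{standard} if a
subgroup of finite index is a uniform lattice of a conjugate of one of these
groups. No other signature can be reached by lattices of reductive subgroups
\cite{To}, \cite{BT}.

Much less is known about arbitrary cocompact groups. Kassel, Morita and
Tholozan \cite{KMT} proved that $p$ must be smaller than the Hurwitz--Radon
number of $q$. Li and Riestenberg \cite{LR} excluded $X(2,4)$. Kannaka and
Kobayashi \cite{KK} determined which standard forms can be deformed, and found
Zariski dense deformations for $X(3,4)$.

Kobayashi and Yoshino solved a tangential version of Conjecture~\ref{conj}.
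Its answer, the Hurwitz--Radon condition, is longer than the conjectured list.
We consider another version, which concerns $X(p,q)$ itself.

\medskip\noindent
{\bf Problem A.} How fast can a discontinuous group for $X(p,q)$ grow? In which
signatures, and by which groups, is the maximum attained?
\medskip

Throughout, we assume $1\leq p<q$ and $q\geq3$. For $p\geq q$ every
discontinuous group is finite, so this only omits $X(1,2)$. Put $r=p+1$. Let
$s_1(g)\geq\dots\geq s_r(g)\geq1$ be the $r$ largest singular values of
$g\in O(r,q)$, and set
\[
D(g)=s_1(g)\cdots s_r(g),\qquad
\delta(\Gamma)=\inf\Bigl\{s>0:\sum_{\gamma\in\Gamma}D(\gamma)^{-s}<\infty\Bigr\},
\qquad \delta_0=\frac{p+q-1}{p+1}.
\]
We say that $\Gamma$ is \emph{sharp} if it is finitely generated and
$\log s_r(\gamma)\geq c|\gamma|-c'$ for some $c,c'>0$, where $|\gamma|$ is the
word length. Every cocompact discontinuous group is sharp \cite{KT}.

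\begin{thm}[see Section~\ref{sec:growth}]\label{thm:growth}
\begin{enumerate}
\item[\rm 1)] Every discontinuous group $\Gamma$ for $X(p,q)$ satisfies
$\delta(\Gamma)\leq\delta_0$.
\item[\rm 2)] If $\Gamma$ is sharp, then $\delta(\Gamma)=\delta_0$ if and only
if $\Gamma$ is standard.
\item[\rm 3)] There is a sharp group with $\delta(\Gamma)=\delta_0$ if and only
if $(p,q)$ is $(1,2n)$, $(3,4n)$ or $(7,8)$.
\end{enumerate}
\end{thm}

Cocompactness is a conclusion in (2), not an assumption. Sharpness cannot be
dropped there, since non-uniform lattices of $L$ have the same exponent.

\begin{thm}[see Section~\ref{sec:zariski}]\label{thm:zariski}
Let $\Gamma$ be a cocompact discontinuous group for $X(p,q)$, and let $L$ be
the identity component of its Zariski closure. Then one of the following holds.
\begin{enumerate}
\item[\rm a)] $\Gamma$ is standard.
\item[\rm b)] $L=SO_0(p+1,q)$, that is, $\Gamma$ is Zariski dense.
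\item[\rm c)] $p=3$, and $[L,L]$ is $SU(2,q/2)$, or else $q=4$ and
$L=Spin(3,4)$.
\end{enumerate}
\end{thm}

In Lorentz signature, an alternative of this kind goes back to Zeghib
\cite{Ze}. Combining the two theorems with \cite{KMT}, which shows that $4$
divides $q$ when $p=3$, we obtain:

\begin{cor}
\begin{enumerate}
\item[\rm 1)] For a cocompact discontinuous group $\Gamma$ for $X(7,8)$, the
following are equivalent: $\Gamma$ is virtually a uniform lattice of a
conjugate of $Spin(1,8)$; $\Gamma$ is not Zariski dense;
$\delta(\Gamma)=7/4$.
\item[\rm 2)] Any counterexample $\Gamma$ to Conjecture~\ref{conj} is Zariski
dense and satisfies $\delta(\Gamma)<\delta_0$.
\end{enumerate}
\end{cor}

These results fall short of Conjecture~\ref{conj}, and they exclude no further
signature unconditionally. What is missing is the inequality
$\delta(\Gamma)\geq\delta_0$ for cocompact groups in the remaining signatures.
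It does not hold in every signature, as the Zariski dense groups for $X(3,4)$
show. We also leave open whether $X(7,8)$ has a Zariski dense cocompact
discontinuous group.

Theorem~\ref{thm:growth} belongs to the family of entropy rigidity theorems
that begins with Bowen \cite{Bow} and includes Potrie--Sambarino \cite{PS}.
Computing a critical exponent from the Lebesgue measure of shadows is an idea
of Sullivan \cite{Su}, used in higher rank by Pozzetti--Sambarino--Wienhard
\cite{PSW}. Here the measure lives on the space of null lines, which the limit
planes of a cocompact group fill without overlap.

Section~\ref{sec:examples} lists the standard examples.
Section~\ref{sec:methods} collects the tools and proves two lemmas on null
lines. Sections~\ref{sec:zariski} and~\ref{sec:growth} prove the theorems.

\section{Examples}\label{sec:examples}

\subsection{Notation}

Let $V=\R^r\oplus\R^q$, with the quadratic form $Q(u,u')=|u|^2-|u'|^2$ and the
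Euclidean norm $|\cdot|$. Then $X(p,q)=\{Q=1\}$. The symbol $\perp$ always
refers to $Q$. We put
\[
G=O(r,q),\qquad K=O(r)\times O(q),\qquad N=p+q-1,
\]
so that $\delta_0=N/r$ and $N-r=q-2\geq1$.

Let $\cN\subset\PP(V)$ be the space of null lines. It has dimension $N$. Let
$m$ be its $K$-invariant probability measure. The invariant measure on the null
cone is homogeneous of degree $N$. Hence, representing lines by unit vectors,
we have
\begin{equation}\label{eq:jac}
m(gY)=\int_Y|gv|^{-N}\,dm(v)\qquad(g\in G,\ Y\subset\cN).
\end{equation}
We write $a\asymp b$ if $a/b$ is bounded above and below by positive constants.

\subsection{Standard forms}

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c|c}
$(p,q)$ & $L$ & $\delta_0$\\ \hline
$(1,2n)$ & $U(1,n)$ & $n$\\
$(3,4n)$ & $Sp(1,n)\cdot Sp(1)$ & $n+\frac12$\\
$(7,8)$ & $Spin(1,8)$ & $\frac74$
\end{tabular}

\smallskip{\bf Table 2.1}
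\end{center}

Each $L$ has real rank one, has a symmetric space of dimension $q$, and acts
properly and cocompactly on $X(p,q)$. Moreover
\begin{equation}\label{eq:conf}
s_1(g)=\dots=s_r(g)\qquad(g\in L);
\end{equation}
see \cite[Sections 4.1 and 4.9]{KY}.

\section{Methods}\label{sec:methods}

\subsection{Known results}

\begin{fact}\label{fact:basic}
\begin{enumerate}
\item[\rm 1)] {\rm(\cite{Be96}, \cite{Ko96})} A discrete subgroup
$\Gamma\subset G$ is discontinuous if and only if $s_r(\gamma)\to\infty$ on
$\Gamma$.
\item[\rm 2)] {\rm(\cite{Ko89})} A finitely generated discontinuous group has
$\vcd\Gamma\leq q$, with equality if and only if it is cocompact.
\item[\rm 3)] {\rm(\cite{KT})} A cocompact discontinuous group is sharp.
\end{enumerate}
\end{fact}

Suppose $s_r(g)>1$. Let $E_g$ and $F_g$ be the sums of the eigenspaces of
${}^tgg$ for the eigenvalues $>1$ and $<1$, respectively. Both are totally
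isotropic $r$-planes. The Euclidean projection $\pr_g:V\to E_g$ has kernel
$F_g^\perp$, and $g$ expands no vector of $F_g^\perp$. Therefore, for each
$c>0$,
\begin{equation}\label{eq:top}
|gv|\asymp|g\pr_gv|\qquad\text{if }|\pr_gv|\geq c|v|,
\end{equation}
with constants depending only on $c$. A null vector orthogonal to a totally
isotropic $r$-plane lies in that plane, because $r\leq q$.

A sharp group is Anosov with respect to the stabilizer of an $r$-plane. We use
this in the following form.

\begin{fact}[\cite{KLP}, \cite{BPS}]\label{fact:anosov}
A sharp group $\Gamma$ is word hyperbolic. There is a continuous equivariant
map $\xi$ from $\bG$ to the space of totally isotropic $r$-planes with the
following properties.
\begin{enumerate}
\item[\rm 1)] $\xi(x)\cap\xi(y)^\perp=0$ for $x\neq y$.
\item[\rm 2)] If $\gamma_n\to x$ and $\gamma_n^{-1}\to y$, then
$\gamma_nE_{\gamma_n}\to\xi(x)$ and $F_{\gamma_n}\to\xi(y)$.
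\item[\rm 3)] If $g\in\Gamma$ has infinite order and attracting point $g^+$,
then $\xi(g^+)$ is the sum of the generalized eigenspaces of $g$ for the
eigenvalues of modulus $>1$.
\end{enumerate}
\end{fact}

A virtually cyclic sharp group has $\delta=0$ and is not cocompact. From now
on, sharp groups are assumed not to be virtually cyclic. Then $\Gamma$ acts
minimally on $\bG$, and attracting points are dense. By Bestvina--Mess
\cite{BM}, we have $\dim\bG=\vcd\Gamma-1$, and the integral \v Cech cohomology
of $\bG$ is non-zero in this degree.

The \emph{shadow} $O_R(\gamma)\subset\bG$ consists of the endpoints of geodesic
rays from $e$ that pass within distance $R$ of $\gamma$. Fix a large $R$ and
write $O(\gamma)=O_R(\gamma)$. Shadows are comparable to balls of a visual
metric, and have the following standard properties.
\begin{enumerate}
\item[(O1)] If $\gamma_n^{-1}\to y\in\bG$, then for large $n$ the sets
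$\gamma_n^{-1}O(\gamma_n)$ lie in a fixed compact subset of
$\bG\setminus\{y\}$ and contain a fixed non-empty open set.
\item[(O2)] The shadows $O(\gamma)$ with $|\gamma|=n$ cover $\bG$, with
multiplicity bounded independently of $n$.
\item[(O3)] There is $R'$ such that $O(\gamma')\subset O_{R'}(\gamma)$ whenever
$O(\gamma)\cap O(\gamma')\neq\emptyset$ and $|\gamma'|\geq|\gamma|$.
\end{enumerate}
By (O1), Fact~\ref{fact:anosov} and \eqref{eq:top}, the singular values of the
restriction $\gamma|_{\xi(x)}$ satisfy
\begin{equation}\label{eq:sing}
s_i(\gamma|_{\xi(x)})\asymp s_i(\gamma)\qquad
(x\in\gamma^{-1}O_R(\gamma),\ 1\leq i\leq r).
\end{equation}
This holds for every fixed $R$, with constants depending on $R$.

\begin{fact}[\cite{Sa}, \cite{CZZ}]\label{fact:PS}
Let $\Gamma$ be sharp, and put $\delta=\delta(\Gamma)$. Then
$\sum_\gamma D(\gamma)^{-\delta}=\infty$. There is a probability measure $\nu$
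on $\bG$ such that
\[
\nu(\gamma A)=\int_A\bigl|\det(\gamma|_{\xi(x)})\bigr|^{-\delta}d\nu(x),
\qquad \nu(O_R(\gamma))\asymp D(\gamma)^{-\delta}
\]
for all $\gamma\in\Gamma$, all Borel sets $A$, and each sufficiently large $R$.
\end{fact}

Here determinants are taken with respect to Euclidean norms. The second formula
shows that $\nu$ is doubling and has full support. In particular, Lebesgue's
density theorem holds for $\nu$.

\subsection{Null lines in the limit planes}

For a sharp group, put $Z=\bigcup_{x\in\bG}\PP(\xi(x))$. This is a compact
subset of $\cN$, and the union is disjoint. Let $\pi:Z\to\bG$ be the resulting
continuous equivariant map. Each $\xi(x)$ is the graph of a linear isometry
$A_x:\R^r\to\R^q$.

\begin{la}\label{la:fill}
If $\Gamma$ is cocompact, then $(x,u)\mapsto(A_xu,u)$ is a homeomorphism
$\bG\times S^{r-1}\to S^{q-1}\times S^{r-1}$. In particular, $Z=\cN$ and $\bG$
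is homeomorphic to $S^{q-1}$.
\end{la}

\begin{proof}
For fixed $u$, the map $x\mapsto A_xu$ is continuous, and is injective by
Fact~\ref{fact:anosov}(1). A proper closed subset of $S^{q-1}$ has no \v Cech
cohomology in degree $q-1$, whereas $\bG$ does. Hence the map is onto.
\end{proof}

\subsection{A volume estimate}

Let $a=\operatorname{diag}(s_1,\dots,s_r)$ with $s_1\geq\dots\geq s_r>0$, and
let $s\geq r$. The substitution $u\mapsto a^{-1}u/|a^{-1}u|$ gives
\begin{equation}\label{eq:int}
\int_{S^{r-1}}|au|^{-s}du=\frac1{\det a}\int_{S^{r-1}}|a^{-1}u|^{s-r}du
\asymp\frac{s_r^{\,r-s}}{\det a}.
\end{equation}
The value for $s=N$ is the weight that governs the whole argument.

\begin{dfn}
We set $w(g)=D(g)^{-1}s_r(g)^{-(q-2)}$ for $g\in G$.
\end{dfn}

Since $w\,D^{\delta_0}=(D^{1/r}/s_r)^{q-2}$ and $D\geq s_1s_r^{r-1}$, we have
\begin{equation}\label{eq:w}
w(g)\geq D(g)^{-\delta_0}\left(\frac{s_1(g)}{s_r(g)}\right)^{\varepsilon},
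\qquad\varepsilon=\frac{q-2}{r}>0.
\end{equation}
If $s_1(g)=s_r(g)$, then $w(g)=D(g)^{-\delta_0}$.

For a totally isotropic $r$-plane $F$, consider the projection
\[
\varpi_F:\cN\setminus\PP(F)\longrightarrow\PP(V/F^\perp).
\]
It is a surjective submersion with fibers of dimension $q-1$. We give the
target the uniform measure of its Euclidean quotient norm.

\begin{la}\label{la:vol}
Let $c>0$, let $g\in G$ satisfy $s_r(g)>1$, and let $Y\subset\cN$ be a Borel set
at distance at least $c$ from $\PP(F_g)$. Suppose that the image of $m|_Y$
under $\varpi_{F_g}$ has density at least $c$. Then $m(gY)\asymp w(g)$, with
constants depending only on $c$.
\end{la}

\begin{proof}
For unit vectors $v$ representing points of $Y$, the norm $|\pr_gv|$ is bounded
below. By \eqref{eq:top}, $|gv|\asymp|gu|$, where $u=\pr_gv/|\pr_gv|$. The
distribution of $u$ has density bounded below by assumption. It is also bounded
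above, since $Y$ lies in a compact set on which $\varpi_{F_g}$ is a submersion.
These bounds are uniform in $g$, because $K$ is transitive on totally isotropic
$r$-planes. Now apply \eqref{eq:jac} and \eqref{eq:int}.
\end{proof}

\section{Zariski closures}\label{sec:zariski}

In this section $\Gamma$ is cocompact. Passing to a subgroup of finite index,
we assume $\Gamma\subset L$.

\subsection{Irreducibility and transitivity}

\begin{la}\label{la:trans}
The group $L$ acts irreducibly on $V$, and so is reductive with compact center.
A compact form of $L_\C$ acts transitively on the sphere $S^{r+q-1}$.
\end{la}

\begin{proof}
An $L$-invariant polynomial is bounded on $X(p,q)$, by cocompactness. It is
therefore constant along the orbits of unipotent one-parameter subgroups of
$G$. These subgroups generate $SO_0(r,q)$, so the polynomial is constant on
$X(p,q)$. It follows that the invariants of $L$ on $V$ form the ring $\R[Q]$.

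Let $W\neq0$ be an invariant totally isotropic subspace. The function
$x\mapsto\dim(W\cap\xi(x))$ is invariant and upper semicontinuous. By
minimality it is a constant $j$. By Lemma~\ref{la:fill}, $j\geq1$ and $\PP(W)$
is an $\R\PP^{j-1}$-bundle over $S^{q-1}$. As $\dim W\leq r\leq q$, this forces
$j=1$ and $\R\PP^{q-1}\cong S^{q-1}$. This is impossible for $q\geq3$.

Thus every invariant subspace $U$ is non-degenerate. If $v_U$ denotes the
$U$-component of $v\in U\oplus U^\perp$, then $Q(v_U)$ is an invariant, hence a
multiple of $Q$. So $U=0$ or $U=V$.

It follows that $L$ is reductive. Its center consists of real or complex
scalars preserving $Q$, and is compact. A compact form of $L_\C$ lies in a
compact form $SO(r+q)$ of $SO(V_\C)$, and its invariants are generated by the
quadratic form. Invariant polynomials separate the orbits of a compact group.
Hence the sphere is a single orbit.
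\end{proof}

\subsection{Complex structures}

\begin{la}\label{la:complex}
Suppose that all the planes $\xi(x)$ are stable under a complex structure on
$V$ that preserves $Q$. Then $r\leq4$.
\end{la}

\begin{proof}
After a conjugation, we may assume that the complex structure preserves the
decomposition $V=\R^r\oplus\R^q=\C^a\oplus\C^b$. Then each $A_x$ is complex
linear. The homeomorphism of Lemma~\ref{la:fill} is thus $U(1)$-equivariant,
where $U(1)$ acts trivially on $\bG$.

Dividing by $U(1)$, we see that the sphere bundle of $\mathcal O(1)^{\oplus b}$
over $\C\PP^{a-1}$ is topologically trivial. By coning, the vector bundle is
trivial as a topological $\R^{2b}$-bundle. Rational Pontryagin classes are
topological invariants \cite{No}. Hence the first Pontryagin class $bh^2$
vanishes, where $h$ generates $H^2(\C\PP^{a-1})$. This gives $a\leq2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:zariski}}

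We use the classification of compact connected linear groups that are
transitive on spheres \cite{MS}, \cite{Bo}. Since $\dim V\geq5$,
Lemma~\ref{la:trans} leaves four cases for $L_\C$.

\medskip\noindent
{\bf Case 1)} $L_\C=SO(V_\C)$. This is conclusion (b).

\medskip\noindent
{\bf Case 2)} $L_\C=SL(W)$ or $GL(W)$, acting on $W\oplus W^*$, with
$\dim W\geq3$.

The two summands are inequivalent and $V$ is irreducible, so complex
conjugation exchanges them. Hence $[L,L]=SU(a,b)$ and $L\subset U(a,b)$, where
$r=2a$. By Fact~\ref{fact:anosov}(3) and the density of attracting points, all
limit planes are complex. Lemma~\ref{la:complex} gives $a\leq2$. If $a=2$, we
have conclusion (c). If $a=1$, then $L\subset U(1,q/2)$.

\medskip\noindent
{\bf Case 3)} $L_\C=Sp(k,\C)\cdot S$, acting on $\C^{2k}\otimes\C^2$, with
$k\geq2$ and $S\subset SL(2,\C)$.

The centralizer of the first factor in $SO(r,q)$ is a real form of $SL(2,\C)$.
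Suppose first that it is compact. Then $L\subset Sp(a,b)\cdot Sp(1)$ with
$r=4a$. The compact factor does not affect the moduli of eigenvalues, so the
limit planes are quaternionic. Lemma~\ref{la:complex} gives $a=1$.

Suppose next that it is split. Then $L\subset Sp(k,\R)\cdot SL(2,\R)$ acts on
$\R^{2k}\otimes\R^2$, and $r=q=2k$. By Fact~\ref{fact:anosov}(3), the plane at
an attracting point has the form
\[
U\otimes\R^2+U'\otimes\ell.
\]
Here $U$ is isotropic for the symplectic form, $U'$ is its symplectic
orthogonal, and $\ell\subset\R^2$ is a line. For each $j=\dim U$ such planes
form a compact invariant set, and these sets are disjoint. By minimality, all
limit planes have this form with a single value of $j$.

Suppose $j<k$. Then $\ell$ is determined by the plane and depends continuously
on $x$. Any two of the spaces $U'$ intersect non-trivially. So
Fact~\ref{fact:anosov}(1) makes $x\mapsto\ell(x)$ an injection of $S^{2k-1}$
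into a circle, which is absurd.

Suppose $j=k$. Then the projective spaces $\PP(U(x))$ are pairwise disjoint.
They form an $\R\PP^{k-1}$-bundle over $S^{2k-1}$ inside $\R\PP^{2k-1}$, which
is impossible by dimension. Thus the split form does not occur.

\medskip\noindent
{\bf Case 4)} $L_\C$ is $G_2$, $Spin(7)$ or $Spin(9)$, in dimension $7$, $8$ or
$16$.

The non-compact real forms on which the representation is real are
\[
G_{2(2)}\subset O(3,4),\qquad Spin(3,4)\subset O(4,4),\qquad
Spin(1,8),\ Spin(4,5)\subset O(8,8).
\]
The first is excluded by Li \cite[Corollary 1.2]{Li}. The second is in
conclusion (c). The last acts transitively on $X(7,8)$ with stabilizer
$Spin(4,3)$, and this homogeneous space has no compact quotient by
\cite[Tables 3 and 4, case (xii)]{KT}. This leaves $Spin(1,8)$.

\medskip
In the cases not yet assigned to (b) or (c), $L$ is contained in a conjugate of
a group in Table 2.1. The symmetric space of that group has dimension
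$q=\vcd\Gamma$. Hence $\Gamma$ is a uniform lattice in it, and conclusion (a)
holds. \qed

\medskip
The groups in (b) and (c) have real rank at least two, and $L$ is reductive by
Lemma~\ref{la:trans}. We therefore have:

\begin{cor}\label{cor:rankone}
A cocompact discontinuous group whose Zariski closure has real rank one is
standard.
\end{cor}

\section{Growth version of the space form problem}\label{sec:growth}

\subsection{The upper bound}

\begin{proof}[Proof of Theorem~\ref{thm:growth}\,(1)]
Let $s>N$. The set $\{t\in X(p,q):|t|\leq T\}$ has volume $O(T^N)$, so
$|t|^{-s}$ is integrable on $X(p,q)$. Let $B=\{t\in X(p,q):|t|\leq2\}$. By
properness, the translates $\gamma B$ have bounded multiplicity. Thus
\[
\sum_{\gamma\in\Gamma}\int_B|\gamma t|^{-s}dt<\infty.
\]

All but finitely many $\gamma$ satisfy $s_r(\gamma)>1$. For such $\gamma$ and
almost all $t\in B$, put $u=\pr_\gamma t/|\pr_\gamma t|$. Then
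$|\gamma t|\leq2|\gamma u|+2\leq4|\gamma u|$. The set $B$ is $K$-invariant, and
the stabilizer of $E_\gamma$ in $K$ induces the full orthogonal group of
$E_\gamma$. Hence $u$ is uniformly distributed. By \eqref{eq:int},
\[
\int_B|\gamma t|^{-s}dt\geq c\,D(\gamma)^{-1}s_r(\gamma)^{r-s}
\geq c\,D(\gamma)^{-s/r}.
\]
So $\sum D(\gamma)^{-s/r}$ converges for every $s>N$.
\end{proof}

\subsection{A criterion for cocompactness}

\begin{prop}\label{prop:crit}
Let $\Gamma$ be sharp. Then $\Gamma$ is cocompact if and only if
$\sum_\gamma w(\gamma)=\infty$. In that case,
\begin{equation}\label{eq:shadow}
m\bigl(\pi^{-1}O(\gamma)\bigr)\asymp w(\gamma)\qquad(\gamma\in\Gamma).
\end{equation}
\end{prop}

\begin{proof}
Suppose that $\Gamma$ is cocompact, so that $Z=\cN$. Put
$Y_\gamma=\pi^{-1}(\gamma^{-1}O(\gamma))$, and consider a sequence with
$\gamma_n^{-1}\to y$. By (O1) and Fact~\ref{fact:anosov}, the sets
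$Y_{\gamma_n}$ stay away from $\PP(F_{\gamma_n})$. They also contain a fixed
neighborhood of $\PP(\xi(x))$ for some $x\neq y$.

The submersion $\varpi_{\xi(y)}$ maps $\PP(\xi(x))$ onto its whole target. Hence
the hypotheses of Lemma~\ref{la:vol} hold for large $n$, with a constant
independent of $n$. Every sequence of distinct elements has a subsequence of
this kind, so \eqref{eq:shadow} follows. By (O2),
$\sum_{|\gamma|=n}w(\gamma)\asymp1$, and the series diverges.

Suppose now that $\Gamma$ is not cocompact. Then $\dim\bG<q-1$. Put
$\Omega=\cN\setminus Z$. Let $\gamma_n\to x$, $\gamma_n^{-1}\to y$ and
$v_n\to v\in\Omega$. Then $v\notin\xi(y)^\perp$, so the lines $\gamma_nv_n$
accumulate only in $\PP(\xi(x))$, by Fact~\ref{fact:anosov}(2). Hence $\Gamma$
acts properly on $\Omega$.

Let $y\in\bG$. A fiber of $\varpi_{\xi(y)}$ meets each $\PP(\xi(x))$ in at most
one point. If the fiber were contained in $Z$, then $\pi$ would embed a
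$(q-1)$-ball in $\bG$. Hence every fiber meets $\Omega$.

Given $y$ and a point $u$ of the target, take a small closed ball in $\Omega$
centered on the fiber over $u$. For all $F$ near $\xi(y)$, the image under
$\varpi_F$ of the measure $m$ on this ball has density bounded below near $u$.
The set of pairs $(y,u)$ is compact. So a finite union $Y\subset\Omega$ of such
balls satisfies the hypotheses of Lemma~\ref{la:vol}, with one constant, for
all but finitely many $\gamma$. By properness,
\[
\sum_\gamma w(\gamma)\leq C+C\sum_\gamma m(\gamma Y)<\infty. \qedhere
\]
\end{proof}

\subsection{Eigenvalues of an extremal group}

\begin{prop}\label{prop:eigen}
Let $\Gamma$ be cocompact with $\delta(\Gamma)=\delta_0$. Then, for every
$g\in\Gamma$ of infinite order, the eigenvalues of $g$ on $\xi(g^+)$ all have
the same modulus.
\end{prop}

\begin{proof}
Let $\kappa(\gamma,x)$ be the ratio of the largest to the smallest singular
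value of $\gamma|_{\xi(x)}$. Then
\begin{equation}\label{eq:cocycle}
\kappa(\gamma\gamma',x)\leq\kappa(\gamma,\gamma'x)\,\kappa(\gamma',x),\qquad
\kappa(\gamma^{-1},\gamma x)=\kappa(\gamma,x).
\end{equation}
For $M>1$, put
\[
\mathcal E_M=\{x\in\bG:\ \kappa(\gamma^{-1},x)\leq M
\text{ whenever }x\in O(\gamma)\}.
\]
Let $\nu$ be the measure of Fact~\ref{fact:PS}.

\medskip\noindent
{\bf Step 1}: $\nu(\mathcal E_M)>0$ for large $M$.

By \eqref{eq:sing} and \eqref{eq:cocycle}, the complement of $\mathcal E_M$ is
covered by the shadows $O(\gamma)$ with $s_1(\gamma)/s_r(\gamma)\geq M/C$. Go
through these $\gamma$ in order of increasing length, and keep a shadow if it
is disjoint from those already kept. We obtain disjoint shadows $O(\gamma_i)$.
By (O3), the sets $O_{R'}(\gamma_i)$ cover the complement of $\mathcal E_M$.
Using Fact~\ref{fact:PS}, \eqref{eq:w} and \eqref{eq:shadow} in turn, we get
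\begin{align*}
\nu(\bG\setminus\mathcal E_M)
&\leq C\sum_iD(\gamma_i)^{-\delta_0}
\leq CM^{-\varepsilon}\sum_iw(\gamma_i)\\
&\leq CM^{-\varepsilon}\sum_im\bigl(\pi^{-1}O(\gamma_i)\bigr)
\leq CM^{-\varepsilon}.
\end{align*}
Fix $M$ for which this is less than $1$, and write $\mathcal E=\mathcal E_M$.

\medskip\noindent
{\bf Step 2}: Magnification at a density point.

Let $x$ be a density point of $\mathcal E$. Take $\gamma_n\to x$ along a
geodesic ray from $e$, with $\gamma_n^{-1}\to y$. By (O1), there is a non-empty
open set $U\not\ni y$ contained in $\gamma_n^{-1}O(\gamma_n)$ for large $n$. By
\eqref{eq:sing}, the $\nu$-Jacobian of $\gamma_n$ on that set is constant up to
a bounded factor. Hence
\[
\nu(U\setminus\gamma_n^{-1}\mathcal E)\leq
C\,\frac{\nu(O(\gamma_n)\setminus\mathcal E)}{\nu(O(\gamma_n))}
\longrightarrow0.
\]
Since $\nu$ has full support, every point of $U$ is a limit of points
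$\gamma_n^{-1}x_n$ with $x_n\in\mathcal E$.

\medskip\noindent
{\bf Step 3}: Conclusion.

By minimality, we may conjugate $g$ so that $g^+\in U$. Choose
$x_n\in\mathcal E$ with $\gamma_n^{-1}x_n\to g^+$. The points $g^j$, $j\geq0$,
lie within a bounded distance of any geodesic from $y$ to $g^+$. Consequently,
there is a constant $R_g$ with the following property. For each $j\geq0$ and
all large $n$, the point $\gamma_ng^j$ lies within distance $R_g$ of a geodesic
ray from $e$ to $x_n$.

By the definition of $\mathcal E$ and \eqref{eq:cocycle}, we have
$\kappa(g^{-j}\gamma_n^{-1},x_n)\leq C_gM$, where $C_g$ does not depend on $j$.
Applying this for $j$ and for $0$, and using \eqref{eq:cocycle} again, we obtain
\[
\kappa(g^{-j},\gamma_n^{-1}x_n)\leq C_g^2M^2.
\]
Letting $n\to\infty$ gives $\kappa(g^{-j},g^+)\leq C_g^2M^2$ for all $j\geq0$.
Thus the eigenvalues of $g$ on $\xi(g^+)$ have equal moduli.
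\end{proof}

\subsection{Proof of Theorem~\ref{thm:growth}\,(2) and (3)}

Suppose that $\Gamma$ is standard. By \eqref{eq:conf}, we have
$w\asymp D^{-\delta_0}$ on $\Gamma$. Proposition~\ref{prop:crit} then shows that
$\sum D(\gamma)^{-\delta_0}$ diverges. Together with (1), this gives
$\delta(\Gamma)=\delta_0$.

Conversely, let $\Gamma$ be sharp with $\delta(\Gamma)=\delta_0$. By
Fact~\ref{fact:PS} and \eqref{eq:w}, the series $\sum w(\gamma)$ diverges. Hence
$\Gamma$ is cocompact, by Proposition~\ref{prop:crit}. By Lemma~\ref{la:trans},
the identity component $L$ of its Zariski closure is reductive with compact
center.

Let $\mathfrak a_L$ be a maximal split abelian subspace for $L$, contained in
one for $G$, which we identify with $\R^r$. By Proposition~\ref{prop:eigen},
the Jordan projections of the elements of $\Gamma\cap L$ lie in the finite
union of the lines $\R(\pm1,\dots,\pm1)$. By Benoist's theorem \cite{Be97}, the
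closed cone generated by the Jordan projections of a Zariski dense subgroup has
non-empty interior in $\mathfrak a_L$. Hence $\dim\mathfrak a_L=1$, and $\Gamma$
is standard by Corollary~\ref{cor:rankone}. This proves (2).

Standard groups exist exactly in the signatures of Table 2.1, and they are
sharp. So (3) follows from (2). \qed

\end{document}
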